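\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\jn}{\jap{\nabla}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\br}{\mathbf r}
\newcommand{\db}{\bar\partial}
\newcommand{\step}[1]{\smallskip\noindent\underline{\it #1}:}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Sharp decay rates for resonant 1D Klein-Gordon equations]{Sharp decay rates for 1D Klein-Gordon equations with resonant quadratic and long-range cubic nonlinearities}
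\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the decay rate of small solutions to the one-dimensional Klein-Gordon equation with a localized quadratic term $\alpha(x)u^2$ and a cubic term $\beta_0u^3$, for every $\beta_0\neq0$ and with no non-resonance assumption. There is a critical coupling $\beta_*=-\frac\pi3|\widehat\alpha(\sqrt3)|^2$. The generic rate is $(\log t/t)^{1/2}$ for $\beta_*<\beta_0<0$ and $(\log\log t/t)^{1/2}$ for $\beta_0=\beta_*$, and in both cases we find the exact constant. For all other $\beta_0\ne0$ the rate is $t^{-1/2}$. The proof treats the equation as a forced sinh-Gordon or sine-Gordon equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{KG}
(\partial_t^2-\partial_x^2+1)u=\alpha(x)u^2+\beta_0u^3+\beta(x)u^3\ \text{ on }\R^{1+1},\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),
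\end{equation}
with real Schwartz coefficients $\alpha,\beta$, a constant $\beta_0\in\R$, and small real data. Conservation of energy makes such solutions global. We find their sharp rate of decay for all $\alpha$, $\beta$ and all $\beta_0\neq0$.

\subsection{Motivation}
Lindblad, L\"uhrmann and Soffer \cite{LLS} proposed \eqref{KG} as a model for perturbations of kinks with a threshold resonance. Near $x=0$ a small solution has size $t^{-1/2}$ and time frequency $1$. Hence $\alpha u^2$ contains a source of size $1/t$ and time frequency $2$, which resonates with the spatial frequencies $\pm\sqrt3$. For $\beta_0=\beta=0$ and $\widehat\alpha(\sqrt3)\ne0$, \cite[Theorem 1.1]{LLS} shows that the decay slows down to $t^{-1/2}\log t$ on the rays $x=\pm\frac{\sqrt3}2t$. The second theorem of \cite{LLS} admits the cubic terms but requires $\widehat\alpha(\sqrt3)=0$. The resonant case with $\beta_0\neq0$ is posed there as an open problem. The obstacle is that the weighted norms on which the theory of modified scattering rests grow like $t^{1/2}$.

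\subsection{Main results}
For $|x|<t$ write $t=\rho\cosh\theta_0$, $x=-\rho\sinh\theta_0$. The resonant rays are $\theta_0=\pm\theta_*$, where $\cosh\theta_*=2$. Set
\[
d(\theta):=\min\bigl\{1,\bigl||\theta|-\theta_*\bigr|\bigr\},\qquad \beta_*:=-\frac\pi3|\widehat\alpha(\sqrt3)|^2,\qquad \widehat\alpha(\xi):=\frac1{\sqrt{2\pi}}\int e^{-ix\xi}\alpha\,dx .
\]
To an amplitude $A_0\in\mathbb C$ we associate
\begin{equation}\label{defA}
\kappa^2:=\tfrac94|A_0|^4\beta_0(\beta_*-\beta_0),\qquad \cA(\ell):=1+\tfrac94|A_0|^4\beta_0\beta_*\Bigl(\frac{\sinh\kappa\ell}{\kappa}\Bigr)^2,\quad \ell\geq0,
\end{equation}
where the quotient means $\ell$ if $\kappa=0$. For $\beta_0\notin[\beta_*,0]$, $\cA$ stays between $1$ and $\beta_0/(\beta_0-\beta_*)>0$. For $A_0\ne0$ it increases quadratically if $\beta_0=\beta_*<0$, and exponentially if $\beta_*<\beta_0<0$.

\begin{theorem}[Decay and asymptotics]\label{T1}
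There are absolute constants $N$ and $\delta>0$ with the following property. Given $\alpha,\beta$ and $\beta_0\neq0$, there is $\eps_0>0$ such that whenever
\[
\eps:=\|\jap x^Nu_0\|_{H^{N+1}}+\|\jap x^Nu_1\|_{H^N}\le\eps_0,
\]
there is a continuous function $A:\R\setminus\{\pm\theta_*\}\to\mathbb C$ for which the solution of \eqref{KG} satisfies the following for $t\ge1$, with $A_0:=A(0)$.
\begin{itemize}
\item For $|x|\ge t$ one has $u=O(\eps t^{-1/2-\delta})$. For $|x|<t$ and $d(\theta_0)\ge t^{-\delta}$,
\begin{equation}\label{asy}
u(t,x)=\frac2{\sqrt\rho}\Re\Bigl(A(\theta_0)e^{i\rho-\frac{3i}2\beta_0|A(\theta_0)|^2\log\rho}\Bigr)+O(\eps t^{-\frac12-\delta}).
\end{equation}
\item One has $A_0=\frac12e^{i\pi/4}(\widehat u_0(0)-i\widehat u_1(0))+O(\eps^2)$, and $|A(\theta)|\lesssim\eps(\cosh\theta)^{-5}$ for $d(\theta)\geq\frac18$. For all $\theta\neq\pm\theta_*$,
\begin{equation}\label{prof}
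e^{-3\pi\beta_0|A(\theta)|^2}=(1+O(\eps))\,\cA\bigl(\log\tfrac1{d(\theta)}\bigr).
\end{equation}
\item One has
\begin{equation}\label{dec}
\|(u,u_t,u_x)(t)\|_{L^\infty}^2\lesssim t^{-1}\bigl(1+|\log\cA(\log t)|\bigr).
\end{equation}
In particular $\|u(t)\|_{L^\infty}\lesssim t^{-1/2}$ if $\beta_0\notin[\beta_*,0]$ or if $A_0=0$.
\end{itemize}
\end{theorem}

In all remaining cases the free rate fails, and the size of the solution can be found exactly.

\begin{theorem}[Slow decay]\label{T2}
In Theorem \ref{T1} suppose that $\beta_*\le\beta_0<0$ and $A_0\ne0$. Then as $t\to\infty$,
\begin{equation}\label{slow}
\|u(t)\|_{L^\infty}=(1+o(1))\begin{cases}
\dfrac{2|A_0|}{\sqrt\pi}\Bigl(\dfrac{\beta_*}{\beta_0}-1\Bigr)^{1/4}\sqrt{\dfrac{\log t}t},&\beta_*<\beta_0<0,\\[3mm]
\dfrac4{\pi|\widehat\alpha(\sqrt3)|}\sqrt{\dfrac{\log\log t}t},&\beta_0=\beta_*.
\end{cases}
\end{equation}
Moreover, uniformly in the resonant zone $d(\theta_0)\le t^{-\delta}$,
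\begin{equation}\label{amp}
u^2+e^{-2\theta_0}(u_t+u_x)^2=\frac{8+o(1)}{3\pi|\beta_0|\,t}\log\cA\Bigl(\log\frac1{d(\theta_0)+t^{-1/2}}\Bigr).
\end{equation}
\end{theorem}

\begin{remark}
The condition $A_0\neq0$ holds for all small nonzero multiples of any data with $(\int u_0,\int u_1)\ne(0,0)$. For such data the rate $t^{-1/2}$ in Theorem \ref{T1} is sharp by \eqref{asy}. Together with \cite[Theorem 1.1]{LLS}, this gives the sharp rate for the nonlinearity $\alpha u^2+\beta_0u^3$ with resonant $\alpha$ and every real $\beta_0$. At $\beta_0=\beta_*$ the constant in \eqref{slow} does not depend on the data.
\end{remark}

\begin{remark}
We assume more smoothness and decay than \cite{LLS}, and we have not tried to minimize $N$. The constants depend on $\alpha,\beta,\beta_0$. We do not determine the phase of $u$ in the resonant zone.
\end{remark}

\subsection{Related works}
Modified scattering for constant coefficients goes back to Delort \cite{Del}. The logarithmic slow-down of \cite{LLS} was extended to non-generic potentials in \cite{LLSS}, again without a long-range term. Germain and Pusateri \cite{GP} allow long-range terms, provided the solution vanishes at zero distorted frequency. When a resonant source caused by a threshold resonance is coupled to a long-range cubic term, the results in the literature known to us hold on finite time intervals. Near the soliton of the cubic equation, L\"uhrmann and Schlag \cite{LS} reach times $\exp(c\eps^{-1/4})$. Palacios and Pusateri \cite{PP} control the local energy up to times $\exp(c\eps^{-q})$ for $q<\frac43$. For a resonant source due to an internal mode, a global result with a quartic term in place of the cubic one appears in \cite{CDKP}.

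Our method borrows from integrable systems. The evolution of scattering data under a perturbation is classical \cite{Kaup}. Deift and Zhou \cite{DZ02} built a rigorous theory on it for short-range perturbations of the defocusing Schr\"odinger equation; see also \cite{CLT}. Subsection \ref{ss:sp} uses the $\db$ version \cite{DMM} of nonlinear steepest descent \cite{DZ93} with the model problem of Its \cite{Its}, as was done for sine-Gordon in \cite{CLL}. The transmission coefficient at an imaginary spectral parameter is used as in \cite{KVZ,KT}, and \eqref{trace} is a trace formula of Deift--Trubowitz type \cite{DT}. The weight in Section \ref{s:res} is modeled on the $g$-function of \cite{DVZ}. The last step is in the spirit of reflectionless limits \cite{Rem}.

\subsection{Proof ideas}
Up to quintic terms, $u-\beta_0u^3$ is the sinh-Gordon or sine-Gordon nonlinearity. We therefore replace the Fourier transform of the profile by the scattering matrix $S(t,\theta)$ of the Lax operator. This removes the cubic term exactly. At $\theta=\theta_*$ the quadratic source gives, to leading order,
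\[
t\partial_tS=S\begin{pmatrix}0&g_0t^{2i\nu_0}\\ \pm\bar g_0t^{-2i\nu_0}&0\end{pmatrix},\qquad \pm|g_0|^2=\tfrac94|A_0|^4\beta_0\beta_*,\quad \nu_0=-\tfrac32\beta_0|A_0|^2 .
\]
The phase correction $\nu_0$ at the origin detunes the resonance. The exponents of this system are $\pm\kappa$, which explains \eqref{defA} and the value of $\beta_*$.

Section \ref{s:data} shows that $S$ is regular away from $\pm\theta_*$, by means of a local decay estimate that comes from the conformal energy. Section \ref{s:asy} derives the asymptotics at the origin and justifies the system above. For $\beta_*\le\beta_0<0$ the modulus of the reflection coefficient tends to $1$ at $\pm\theta_*$, and perturbative estimates lose powers of $t$. Section \ref{s:res} avoids this loss through a sum rule whose main terms are positive.

\section{Preliminaries}

\subsection{Notation and conventions}
We choose $\delta$ small, then $N$ large, then $\eps_0$ small. Implicit constants and the small constants $c_0>0$ may depend on $\alpha,\beta,\beta_0,\delta,N$. The symbol $t^{q+}$ means $\jap t^{q+C\delta}$ with an absolute $C$ independent of $\delta$ and $N$. We write $\partial u=(u_t,u_x)$, $p=u_t+u_x$, $Z=t\partial_x+x\partial_t$, and $\cN$ for the right-hand side of \eqref{KG}. For a function of time, $\Delta g=g(t_2)-g(t_1)$ with $1\le T\le t_1\le t_2\le2T$. We fix a smooth even $0\le\chi\le1$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Finally, $e_+=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, $e_-=e_+^{T}$, $\sigma_1=e_++e_-$, and $\sigma_3=\operatorname{diag}(1,-1)$.

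\subsection{The Lax pair}
Let $c^2=-6\beta_0$ and $\iota=\operatorname{sign}c^2$. Then \eqref{KG} reads
\[
u_{tt}-u_{xx}+c^{-1}\sinh cu=F:=\alpha u^2+\beta u^3+F_5,\qquad F_5=O(u^5).
\]
The spectral parameter is $\lambda=e^z$, $z=\theta+i\eta$. Put $\xi=\sinh z$, $\omega=\cosh z$ and $\phi=t\omega+x\xi$. As a weight in estimates, $\omega$ means $\cosh\theta$. The matrices
\[
U=\frac{i\lambda}4\sigma_3+\frac{cp}4\sigma_1-\frac i{4\lambda}e^{cu\sigma_1}\sigma_3=:\frac{i\xi}2\sigma_3+Q,\qquad V=\frac{i\lambda}4\sigma_3+\frac{cp}4\sigma_1+\frac i{4\lambda}e^{cu\sigma_1}\sigma_3
\]
satisfy $U_t-V_x+[U,V]=\frac c4F\sigma_1$. With $X^\star=\Sigma\bar X\Sigma^{-1}$, $\Sigma=\iota e_++e_-$, one has
\begin{equation}\label{sym}
U(\bar\lambda)=U(\lambda)^\star,\qquad U(-\lambda)=\sigma_1U(\lambda)\sigma_1 .
\end{equation}
The group $\mathbb G=\{X=X^\star,\ \det X=1\}$ is $SU(1,1)$ if $\beta_0<0$ and $SU(2)$ if $\beta_0>0$.

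For real $\lambda\ne0$ let $\Psi_\pm=m_\pm e^{i\phi\sigma_3/2}\in\mathbb G$ solve $\Psi_x=U\Psi$ with $m_\pm\to I$ as $x\to\pm\infty$. Write $m_+=(\mu_+,\tilde\mu_+)$ and $m_-=(\tilde\mu_-,\mu_-)$ in columns, and set
\[
\mu_+=\binom{a_+}{b_+},\quad\mu_-=\binom{b_-}{a_-},\quad S=\Psi_-^{-1}\Psi_+=\begin{pmatrix}a&\iota\bar b\\ b&\bar a\end{pmatrix},\quad r_+=\frac{\iota\bar b}a,\quad r_-=-\frac ba,\quad\nu=\frac{\log|a|}\pi .
\]
Then
\begin{equation}\label{jump}
a=a_+a_--b_+b_-,\qquad\tilde\mu_\pm=a^{-1}\mu_\mp+r_\pm e^{\pm i\phi}\mu_\pm .
\end{equation}
For $|\lambda|\gtrsim1$ we have $|Q|\lesssim|u|+|p|$. Small $\lambda$ is handled by \emph{reflection}: $e^{-cu\sigma_1/2}\Psi_\pm(t,x,\lambda)$ is the Jost solution $\Psi_\mp(t,-x,1/\lambda)$ for $u(t,-x)$ and the constant $-c$. Reflection replaces $S(\theta)$ by $S(-\theta)^{-1}$ and $p$ by $u_t-u_x$, and it preserves $\beta_*$.

The Volterra equations give the following standard facts. The functions $\mu_\pm$ and $a$ are holomorphic for $\Im\lambda>0$, and bounded and continuous on the closure. Moreover,
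\begin{equation}\label{ends}
m_\pm|_{\lambda=0}=e^{cu\sigma_1/2},\qquad a_\pm=1+O(\lambda^{-1}),\quad b_\pm=\mp\frac{icp}{2\lambda}+O(\lambda^{-2})\quad(\lambda\to\infty).
\end{equation}
The ratios $f_\pm=b_\pm/a_\pm$ solve
\begin{equation}\label{ric}
f_+'=-i\xi f_++Q_{21}-2Q_{11}f_+-Q_{12}f_+^2,\qquad f_-'=i\xi f_-+Q_{12}+2Q_{11}f_--Q_{21}f_-^2 .
\end{equation}
Since $\partial_x\bigl(\Psi^{-1}(\Psi_t-V\Psi)\bigr)=\frac c4F\Psi^{-1}\sigma_1\Psi$, the time evolution is
\begin{gather}
\partial_t\Psi_\pm=V\Psi_\pm+\frac c4\Psi_\pm\int_{\pm\infty}^xF\,\Psi_\pm^{-1}\sigma_1\Psi_\pm\,dx',\qquad \partial_tS=-\frac c4\int F\,\Psi_-^{-1}\sigma_1\Psi_+\,dx,\label{evol}\\
\partial_tr_\pm=\mp\frac c{4a^2}\int Fe^{\mp i\phi}(a_\mp^2-b_\mp^2)\,dx.\label{evolr}
\end{gather}

\subsection{Harmonic analysis tools}

\begin{lemma}\label{smooth}
If $(\partial_t^2-\partial_x^2+1)w=G_1+G_2$, then on any time interval $[0,t]$,
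\[
\|w_x\|_{L^\infty_xL^2_t}\lesssim\|(w,w_t)(0)\|_{H^1\times L^2}+\|G_1\|_{L^1_tL^2_x}+\|G_2\|_{L^1_xL^2_t}.
\]
\end{lemma}
\begin{proof}
For the data use Plancherel's theorem in $t$, and for $G_1$ add Minkowski's inequality. For $G_2$ take the Laplace transform in $t$. The resolvent kernel $e^{-k|x|}/2k$, $\Re k>0$, has $x$-derivative bounded by $\frac12$.
\end{proof}

\begin{lemma}\label{planch}
Let $I$ be an interval, and let $\sup|\Theta|+\int_I\sup_{\theta\in J}|\partial_s\Theta(s,\theta)|\,ds\le1$. Then
\[
\Bigl\|\int_Ig(s)e^{\pm is\varsigma}\Theta\,ds\Bigr\|_{L^2_\theta(J)}\lesssim\|g\|_{L^2(I)}
\]
if $\varsigma=\xi$, or if $\varsigma=\omega$ and $J\subset\{|\theta|\geq\frac12\}$. For $\varsigma=\omega$ and arbitrary $J$ this holds with an extra factor $\jap{|I|}^{1/4}$.
\end{lemma}
\begin{proof}
For $\Theta=1$ this is Plancherel's theorem, combined in the last case with the trivial bound on $|\theta|\le\jap{|I|}^{-1/2}$. In general, integrate by parts and apply the case $\Theta=1$ to the primitive of $ge^{\pm is\varsigma}$.
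\end{proof}

The \emph{standard extension} of $g(\theta)$ is $\mathbf g(\theta+i\eta)=\int g(\theta-\eta y)\chi(2y)\,dy\big/\int\chi(2y)\,dy$. It satisfies
\begin{equation}\label{ext}
|\nabla\mathbf g|\lesssim\frac1\eta\iint_{|y|,|y'|\le1/2}|g(\theta-\eta y)-g(\theta-\eta y')|\,dy\,dy',\qquad\|\nabla\mathbf g(\cdot+i\eta)\|_{L^2}\lesssim\eta^{\sigma-1}\|g\|_{H^\sigma}
\end{equation}
for $0\le\sigma\le1$. For $\eta\le1$ the same holds with a weight $\omega^5$ on both sides.

By $\cP g$ we denote the Poisson extension of $g(\log|\lambda|)$ to $\Im\lambda>0$. Carleson's theorem \cite[Ch.~I]{Gar} gives $\int|\cP g|^2d\mu\lesssim\|\mu\|_C\int|g|^2e^\theta d\theta$ for positive measures $\mu$ on $\{|\theta|\le3,\ 0<\eta\le1\}$, where $\|\mu\|_C=\sup_I\mu(I\times(0,|I|))/|I|$.

The next lemma is the model problem of \cite{Its}, with the dependence on $\nu$ made explicit.

\begin{lemma}\label{PC}
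Let $\mathsf r\in\mathbb C$ and $\nu\in\R$ satisfy $1-\iota|\mathsf r|^2=e^{-2\pi\nu}$. Put
\[
\mathsf b=\frac{e^{\pi\nu/2-i\pi/4}\,\Gamma(1-i\nu)}{\sqrt{2\pi}}\,\mathsf r,\qquad j_+=\mathsf r\zeta^{-2i\nu}e^{i\zeta^2/2},\qquad j_-=-\iota e^{2\pi\nu}\bar{\mathsf r}\zeta^{2i\nu}e^{-i\zeta^2/2},
\]
so that $|\mathsf b|^2=\iota\nu$. There is a holomorphic matrix $P(\zeta)$, $0\le\arg\zeta\le\pi$, with $\det P=1$, $|P|\lesssim e^{C|\nu|}$, and $P(I+j_\pm e_\pm)\in\mathbb G$ for $\pm\zeta>0$. For $|\zeta|\ge1$ and $\arg\zeta$ in $[0,\frac\pi4]$, $[\frac\pi4,\frac{3\pi}4]$, $[\frac{3\pi}4,\pi]$ respectively, the matrices $P(I+j_+e_+)$, $P$, $P(I+j_-e_-)$ equal
\[
I+\zeta^{-1}(\mathsf be_++\iota\bar{\mathsf b}e_-)+O(|\mathsf r|e^{C|\nu|}|\zeta|^{-2}).
\]
\end{lemma}
\begin{proof}
Let $\mathsf E_k(s)=s^{-k}e^{s^2/4}\mathsf D_k(s)$, where $\mathsf D_k$ is the parabolic cylinder function. With $s=e^{-i\pi/4}\zeta$ set
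\[
P=\begin{pmatrix}\mathsf E_{-i\nu}(s)&\mathsf b\zeta^{-1}\mathsf E_{i\nu-1}(-is)\\ \iota\bar{\mathsf b}\zeta^{-1}\mathsf E_{-i\nu-1}(s)&\mathsf E_{i\nu}(-is)\end{pmatrix}.
\]
The connection formula \cite[Ch.~16]{WW} reads $\mathsf E_k(is)=\mathsf E_k(-is)+\frac{i\sqrt{2\pi}}{\Gamma(-k)}s^{-2k-1}e^{-s^2/2}\mathsf E_{-k-1}(s)$. It shows that $P(I+j_+e_+)$ is $P$ with $-is$ replaced by $is$, a matrix fixed by $\star$ for $\zeta>0$. The map $\zeta\mapsto-\bar\zeta$ exchanges $s$ and $\overline{-is}$, and gives the statements for $j_-$.

For $\Re k<0$ one has $\mathsf E_k=\Gamma(-k)^{-1}\int_0^\infty y^{-k-1}e^{-y-y^2/2s^2}dy$. Rotating the path to $\arg y=\frac23\arg s$ gives $|\mathsf E_k|\lesssim e^{C|\Im k|}$ for $|\arg s|\le\frac\pi2$ and $\Re k\in\{-2,-3\}$. The expansions follow from $\mathsf E_k'=k(k-1)s^{-3}\mathsf E_{k-2}$, and Weber's equation gives the bound for $|\zeta|\le1$. Finally $\det P=1$ by Schwarz reflection and Liouville's theorem.
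\end{proof}

\section{Evolution of the Scattering Data}\label{s:data}

Let
\[
B(t)=\jap t^{\frac12}\|(u,\partial u)(t)\|_{L^\infty},\qquad K(t)=\sup_{x,\theta,\pm}|m_\pm|,\qquad K_a(t)=\sup_\theta\bigl(|a|+|a|^{-1}\bigr).
\]
Until Subsection \ref{ss:T1} we work on an interval $[0,T_*]$ on which
\begin{equation}\label{boot}
\eps^{-1}B(t)+K(t)+K_a(t)\le C_0\jap t^\delta ,
\end{equation}
with a fixed large $C_0$. All estimates are uniform in $T_*$. At $t=0$ we have $a=1+O(\eps)$. By the argument principle, $a$ then has no zeros in $\Im\lambda\ge0$ for $t\le T_*$. By the maximum principle, the bounds on $\mu_\pm$ and $a^{\pm1}$ extend to $\Im\lambda\ge0$.

\subsection{Energy estimates}

\begin{lemma}\label{energy}
Let $W=\jap{(|x|-t)_+}^N$. Then $\|W(u,\partial u)\|_{L^2}\lesssim\eps$, and $\|W\partial_x^k(u,\partial u)\|_{L^2}\lesssim\eps\jap t^{2(k+1)\delta}$ for $k\le N$.
\end{lemma}
\begin{proof}
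The energy density $e=\frac12(u_t^2+u_x^2+u^2)-\frac\alpha3u^3-\frac{\beta_0+\beta}4u^4$ satisfies $e_t=(u_tu_x)_x$ and $|u_tu_x|\le e$. Since $W_t+|W_x|\le0$, the integral $\int W^2e\,dx$ is nonincreasing. This gives the first bound, without using \eqref{boot}. Let
\[
E_k=\sum_{j\le k}\bigl(\|W\partial_x^j(u,\partial u)\|_{L^\infty_tL^2_x}+\|\partial_x^{j+1}u\|_{L^\infty_xL^2_t}\bigr)\quad\text{on }[0,t].
\]
The linear weighted energy estimate and Lemma \ref{smooth} give $E_k\lesssim\eps+\sum_{j\le k}\|W\partial_x^j\cN\|_{L^1_tL^2_x}$. Apply the Moser product inequality on unit intervals and use $\|u\|_{L^2_tL^\infty_x}\lesssim\eps\jap t^\delta$. In the quadratic term, place the differentiated factor in $L^\infty_xL^2_t$. We obtain $E_0\lesssim\eps\jap t^{2\delta}$ and $E_k\lesssim\eps+\eps\jap t^{2\delta}(\eps+E_{k-1})$.
\end{proof}

In particular, the part of $(u,\partial u)$ at frequencies above $\jap t^{3\delta}$ is $O(\eps\jap t^{-10})$ in $H^5$. Hence $\|\partial_x^j(u,\partial u)\|_{L^\infty}\lesssim\eps t^{-1/2+}$ for $j\le3$.

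\subsection{Local decay estimates}

\begin{proposition}\label{local}
One has $\|Zu(t)\|_{L^2}\lesssim\eps t^{1/2+}$, and $\|\jap x^{-2}\partial_x^ju\|_{L^2([t_1,t_2]\times\R)}\lesssim\eps T^{-1/2+}$ for $j=2,3$.
\end{proposition}
\begin{proof}
Let $X(t)=\|\jap x^{-2}u_{xx}\|_{L^2}$, $\mathcal X(t)=\|sX(s)\|_{L^2(0,t)}$, and $\cM=\|u\|_{L^2}^2+\|\jn^{-1}u_t\|_{L^2}^2$.

\step{Almost conservation of $\cM$}
At $\lambda=i$ we have $\xi=i$, $Q_{11}=\frac14(1-\cosh cu)$, $Q_{12}=\frac14(cp+\sinh cu)$ and $Q_{21}=\frac14(cp-\sinh cu)$. Solving \eqref{ric} by contraction gives
\[
f_\pm=\tfrac c4\bigl(u+(\partial_x\mp1)^{-1}u_t\bigr)
\]
up to an error that is $O(\eps^3t^{-1+})$ in $L^2$ and $O(\eps^3t^{-3/2+})$ in $L^\infty$. Using \eqref{evol} in the second line, we find
\begin{align*}
\log a(i)&=-\int(Q_{11}+Q_{12}f_+)\,dx=\frac{c^2}{16}\cM+O(\eps^4t^{-1+}),\\
\partial_t\log a(i)&=-\frac c4\int F\frac{f_+-f_-}{1-f_+f_-}\,dx=\frac{c^2}8\int\alpha u^2\jn^{-2}u_t\,dx+O(\eps^4t^{-2+}).
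\end{align*}
Write $\jn^{-2}u_t=u_t+\partial_t\jn^{-2}u_{xx}$. The last integral is then the time derivative of a quantity of size $O(\eps^3t^{-3/2+})$, plus $O(\eps^2t^{-1+}X)$. So for $s\le t$,
\begin{equation}\label{mass}
|\cM(s)-\cM(t)|\lesssim\eps^2s^{-1+}+\eps^2\int_s^t\tau^{-1+}X(\tau)\,d\tau .
\end{equation}

\step{The conformal energy}
Expanding the squares gives
\[
\|Zu\|_{L^2}^2+\|t\jn^{-1}u_{tx}-\jn(xu)\|_{L^2}^2=\int\bigl[(t^2+x^2)(u_t^2+u_x^2+u^2)+4txu_tu_x+2tuu_t\bigr]dx-t^2\cM .
\]
The right side equals $2\mathcal C-t^2\cM+O(\eps^2t^{1+})$, where $\mathcal C=\int[(t^2+x^2)e+2txu_tu_x]\,dx$. By \eqref{KG},
\[
\mathcal C'=2t\|u\|_{L^2}^2+O(\eps^3t^{0+})=t\cM-t\frac d{dt}\int u\jn^{-2}u_t\,dx+O(\eps^3t^{0+}).
\]
Therefore \eqref{mass} yields
\[
\|Zu(t)\|_{L^2}^2\le2\int_0^ts(\cM(s)-\cM(t))\,ds+O(\eps^2t^{1+})\lesssim\eps^2t^{1+}+\eps^2t^{\frac12+}\mathcal X(t).
\]

\step{Local smoothing}
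Apply Lemma \ref{smooth} to $Zu$, with $G_1=3\beta_0u^2Zu$ and $G_2=Z(\alpha u^2+\beta u^3)=O(\eps^2t^{0+}\jap x^{-2})$. Since $tu_{xx}=(Zu)_x-u_t-xu_{tx}$, we get
\[
\mathcal X(t)\lesssim\eps t^{\frac12+}+t^{0+}\sup_{s\le t}\|Zu(s)\|_{L^2}.
\]
The last two displays give $\mathcal X+\|Zu\|_{L^2}\lesssim\eps t^{1/2+}$. The case $j=3$ follows from $j=2$ by the frequency localization noted after Lemma \ref{energy}.
\end{proof}

\subsection{Regularity away from the resonant frequencies}

\begin{lemma}\label{crude}
For real $\theta$ and $k\le N/2$,
\[
|\partial_\theta^k\Psi_\pm|\lesssim\jap t^{(2k+1)\delta}\omega^k(\jap t+|x|)^k,\qquad|\partial_\theta^k(S-I)|\lesssim\eps\jap t\bigl(\jap t^{1+2\delta}\omega\bigr)^k .
\]
Moreover, $|b|\lesssim\eps\omega^{-N/4}$ if $\omega\ge2\jap t^{8\delta}$.
\end{lemma}
\begin{proof}
By reflection let $\theta\ge0$. For $\pm x\ge2\jap t$ the first bound follows from the Volterra equation and Lemma \ref{energy}. For the other $x$, differentiate $\Psi_x=U\Psi$ and use variation of constants, the propagator being $O(\jap t^{2\delta})$. The second bound follows from $S-I=-\int e^{-i\phi\sigma_3/2}Q\Psi_+\,dx$.

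Let $\mathcal R(f)$ be the right side minus the left side of the first equation in \eqref{ric}. Define $f_0=0$ and $f_{n+1}=f_n+\mathcal R(f_n)/i\xi$. With $L=\jap t^{4\delta}$, Lemma \ref{energy} bounds $\partial_x^jQ$ by $\eps\jap t^{1/2}L^j$ in $L^1$, by $\eps L^j$ in $L^2$, and by $\eps L^{j+1}$ in $L^\infty$. For $\xi\geq L^2$, induction gives $\|f_n\|_{L^2}\lesssim\eps$ and $\|\mathcal R(f_n)\|_{L^1}\lesssim\eps\jap t^{1/2}\xi^{-n/2}$ for $n\le N-2$. The function $y=b_+-f_na_+$ solves
\[
y'=(-i\xi-Q_{11}-f_nQ_{12})y+\mathcal R(f_n)a_+,\qquad y(+\infty)=0,\qquad |y(-\infty)|=|b| .
\]
Since $Q_{11}$ is imaginary and $\|f_nQ_{12}\|_{L^1}\lesssim1$, the last claim follows.
\end{proof}

We shall use Lemma \ref{crude} through the following \emph{interpolation principle}. Suppose that $\|g(t)\|_{H^k_\theta}\lesssim\eps\jap t^{2}(t^{1+})^k$ for some integer $k\geq1/\delta$, and that $\|\Delta g\|_{L^2_\theta}\lesssim\eps T^{-\sigma+}$. Then $\|\Delta g\|_{H^{\sigma'}}\lesssim\eps T^{\sigma'-\sigma+}$. Summing over dyadic $T$ gives $\|g(t)\|_{H^{\sigma'}}\lesssim\eps$, for fixed $0<\sigma'<\sigma\le1$ and small $\delta$.

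Let $\varpi=1-2/\omega$, so that $|\varpi|\sim d$.

\begin{proposition}\label{incr}
One has $|\Delta S|\lesssim\eps^2T^{0+}\min\{1,T^{-1/2}/d\}$ and $\|\varpi\Delta S\|_{L^2(\omega\le10T)}\lesssim\eps^2T^{-5/8+}$. Consequently
\begin{equation}\label{reg}
\|\omega^5\varpi\,r_\pm\|_{H^{3/5}}+\|\omega^5\varpi\,\nu\|_{H^{3/5}}\lesssim\eps,\qquad\|\Delta\nu\|_{L^1}\lesssim\eps T^{-\frac12+}.
\end{equation}
\end{proposition}
\begin{proof}
By reflection let $\theta\geq0$. The bound $|\Delta S|\lesssim\eps^2T^{0+}$ follows from $\|F\|_{L^1}\lesssim\eps^2t^{-1+}$. Let $\Phi_\pm=e^{-i\phi\sigma_3/2}\Psi_\pm$, $\Theta_\pm=\Phi_-^{-1}e_\pm\Phi_+$ and $\Theta_0=\Phi_-^{-1}\sigma_3\Phi_+$. Then $\Psi_-^{-1}\sigma_1\Psi_+=\sum_\pm e^{\mp i\phi}\Theta_\pm$. By \eqref{evol}, each $\Theta$ is $O(T^{0+})$, its first derivatives in $t$ and $x$ are $O(T^{-1/2+})$, and
\begin{equation}\label{dTheta}
e^{\mp i\phi}\partial_t\Theta_\pm=\pm\tfrac c4(p\pm iu/\lambda)\Theta_0+O(T^{-1+}).
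\end{equation}
Thus Lemma \ref{planch} applies on intervals of length $T^{1/2}$, at the cost of $T^{0+}$.

\step{The quintic term}
Split the $x$-axis into such intervals $I_j$. By Lemma \ref{energy}, $\sum_j\|F_5\|_{L^2(I_j)}\lesssim\eps^5T^{-2+\frac14+}$. So $F_5$ contributes $O(\eps^2T^{-3/4+})$ to $\Delta S$ in $L^2_\theta$. It contributes $O(\eps^2T^{-1/2+})$ in $L^\infty_\theta$.

\step{Localized remainders}
Suppose that $\|g\|_{L^1_xL^2([t_1,t_2])}\lesssim\eps^2T^{-1+}$, as holds for $g=\beta u^3$. Then $\iint ge^{\mp i\phi}\Theta_\pm\,dt\,dx$ is $O(\eps^2T^{-1/2+})$ in $L^\infty_\theta$. Split $[t_1,t_2]$ into $O(T^{1/2})$ intervals. Lemma \ref{planch} costs $T^{1/8}$ and the summation costs $T^{1/4}$, so the $L^2_\theta$ norm is $O(\eps^2T^{-5/8+})$.

\step{The quadratic term}
As in \cite{LLS}, we filter out the phase. With $v=\frac12e^{-it}(u-iu_t)$ we have $(u,u_t,u_x)=2\Re\bigl(e^{it}(v,iv,v_x)\bigr)$ and $v_t=-\frac i2e^{-it}(u_{xx}+\cN)$. Proposition \ref{local} gives $\|\jap x^{-2}(v_t,v_{tx})\|_{L^2_{t,x}}\lesssim\eps T^{-1/2+}$.

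Insert $u^2=v^2e^{2it}+2|v|^2+\bar v^2e^{-2it}$ and integrate by parts in $t$. The divisors $k\mp\omega$, $k\in\{0,\pm2\}$, cost a factor $O(1/d)$. Apart from this factor, the boundary terms and the error in \eqref{dTheta} give $O(\eps^2T^{-1+})$, and the terms containing $v_t$ are localized remainders. The main term in \eqref{dTheta} gives $\alpha e^{ijt}\Theta_0$, with $j$ odd, times cubic monomials in $v$, $v_x$ and their conjugates. A second integration by parts bounds their contribution by $O(\eps^2T^{-1+})$.

This proves the bounds for $\Delta S$, and by \eqref{boot} they pass to $r_\pm$ and $\nu$. By Lemma \ref{crude} and interpolation, $\omega^5\Delta r_\pm$ and $\omega^5\Delta\nu$ are $O(\eps T^{-10})$ in $H^1\cap L^1$ on $\omega\ge4T^{8\delta}$. Now \eqref{reg} follows from the interpolation principle.
\end{proof}

\section{Asymptotics Away from the Resonant Rays}\label{s:asy}

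\subsection{Stationary phase}\label{ss:sp}
Fix $(t,x)$. We may assume that $t$ exceeds a large constant, since for bounded $t$ all assertions are immediate. Put $\theta_0=\mp\infty$ if $\pm x\ge t$, and let $\omega_0=\cosh\theta_0$ and $h=\frac12t^{-\delta}$. In this subsection the signs $\pm$ refer to the regions $\pm(\theta-\theta_0)\geq0$. Since $\Im\phi=(t\sinh\theta+x\cosh\theta)\sin\eta$, in these regions
\begin{equation}\label{expo}
|e^{\pm i\phi}|\le\exp\bigl(-c_0t\eta\,\omega^{-1}\min\{1,|\theta-\theta_0|\}\bigr),\qquad 0\le\eta\le1 .
\end{equation}
Let $\br_\pm$ be locally Lipschitz extensions of $r_\pm$ to $0\le\eta\le h$. We require that they be the standard ones where $d(\theta)\ge h$, and that $|\br_\pm e^{\pm i\phi}|\lesssim t^{0+}$. Set
\[
\chi_0=\chi\Bigl(\frac\eta{|\theta-\theta_0|}\Bigr)\chi\Bigl(\frac\eta h\Bigr),\qquad\cW=|\db(\chi_0\br_\pm)e^{\pm i\phi}|,\qquad\cE=\iint_{d(\theta)\le h}\cW\,d\theta\,d\eta .
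\]
Define
\begin{equation}\label{defAt}
A(t,\theta)=-\frac2c\,\frac{e^{\pi\nu/2-i\pi/4}\,\Gamma(1-i\nu)}{\sqrt{2\pi}}\,4^{i\nu}e^{2i\vartheta}r_+,\qquad\vartheta(\theta)=\int_{-\infty}^\theta\frac{\nu(\theta')-\nu(\theta)}{\sinh(\theta-\theta')}\,d\theta' .
\end{equation}
Then $\nu=\frac{c^2}4|A|^2=-\frac32\beta_0|A|^2$. Proposition \ref{incr}, together with Lemma \ref{crude} on $|\theta-\theta'|\le T^{-4}$, gives
\begin{equation}\label{conv}
|\Delta A|+|\Delta\nu|\lesssim\eps T^{-\frac12+}\quad\text{if }d(\theta)\ge T^{-\delta}\text{ and }\omega\lesssim T^{0+}.
\end{equation}

\begin{lemma}\label{SP}
\emph{(i)} One always has $|u|+|p|\lesssim KK_a\iint\omega\cW$.

\emph{(ii)} If $d(\theta_0)\ge t^{-\delta}$, then $\iint\omega\cW\lesssim\eps t^{-1/2+}\omega_0^{-3}+\eps t^{-11/20+}+\cE$.

\emph{(iii)} If in addition $\omega_0\le t^{0+}$, then
\[
u-ie^{-\theta_0}p=2\rho^{-\frac12}A(t,\theta_0)e^{i\rho}\rho^{i\nu(t,\theta_0)}+O(\eps t^{-\frac{11}{20}+}+t^{0+}\cE).
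\]
\end{lemma}
\begin{proof}
(i) Since $|a|$ is even in $\lambda$, the Schwarz formula gives $a=D_+D_-$ with
\[
D_\pm(z)=\exp\Bigl(\frac1i\int_{\pm(\theta'-\theta_0)<0}\frac{\nu(\theta')\,d\theta'}{\sinh(\theta'-z)}\Bigr).
\]
Here $K_a^{-1}\le|D_\pm|\le K_a$, $D_\pm\to1$ as $\lambda\to0,\infty$, and $|D_\pm|=1$ on the half-line $\pm(\theta-\theta_0)>0$. For $0\le\eta\le\frac\pi2$ let
\[
M=\bigl(\mu_+/D_+,\ \mu_-/D_-\bigr)\bigl(I+\chi_0\br_\pm D_\pm^2e^{\pm i\phi}e_\pm\bigr).
\]
By \eqref{jump}, $M=m_\pm D_\pm^{\mp\sigma_3}\in\mathbb G$ for $\eta=0$. So the symmetries \eqref{sym} extend $M$ to a bounded function on the $\lambda$-plane, continuous except at $\pm e^{\theta_0}$, and $|\db M|\lesssim KK_a\cW$. The Cauchy--Pompeiu formula and \eqref{ends} give
\begin{equation}\label{CP}
M(z)=I+\frac1\pi\iint\frac{\db M(z')}{e^{z-z'}-1},\qquad\sinh\frac{cu}2=-\frac1\pi\iint\db M_{12},\qquad\frac{icp}2=\frac1\pi\iint e^z\,\db M_{12},
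\end{equation}
with area integrals over $\mathbb C/2\pi i\mathbb Z$. Since $u$ is small, this proves (i).

(ii) On $d\ge h$, \eqref{reg} gives $|\omega^5\br_\pm|\lesssim\eps t^{0+}$ and $\|\omega^5\nabla\br_\pm\|_{L^2_\theta}\lesssim\eps t^{0+}\eta^{-2/5}$. By \eqref{expo},
\[
\|\omega^{-4}\chi_0e^{\pm i\phi}\|_{L^2_\theta}\lesssim\omega_0^{-7/2}(t\eta)^{-1/2}e^{-c_0t\eta^2/\omega_0}+\jap{t\eta}^{-3}.
\]
So the terms with $\db\br_\pm$ give $O(\eps t^{-11/20+})$. The derivative of the first factor of $\chi_0$ is $O(|z-\theta_0|^{-1})$ and is supported where $\eta\sim|\theta-\theta_0|$. It gives $O(\eps t^{-1/2+}\omega_0^{-3})$. The derivative of the second factor gives $O(\eps t^{-2})$.

(iii) Let $\zeta=2\sqrt\rho\sinh\frac{z-\theta_0}2$, so that $\phi=\rho+\zeta^2/2$. Evaluate $\nu$ and $\vartheta$ at $\theta_0$, and apply Lemma \ref{PC} with $\mathsf r=r_+(\theta_0)e^{2i\vartheta}(4\rho)^{i\nu}e^{i\rho}$. Note that $e^{C|\nu|}\lesssim t^{0+}$ and $|\mathsf r|\lesssim\eps t^{0+}$. By \eqref{reg}, $r_\pm$ and $\nu$ have $C^{1/10}$ norm $O(\eps t^{0+})$ on $|\theta-\theta_0|\le h$. We also have
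\[
\int_{-\infty}^{\theta_0}\frac{d\theta'}{\sinh(\theta'-z)}=\log\tanh\frac{z-\theta_0}2,\qquad r_-a^2=-\iota|a|^2\bar r_+ .
\]
Hence the Plemelj--Privalov theorem gives
\[
|\br_\pm D_\pm^2e^{\pm i\phi}-j_\pm|\lesssim\eps t^{0+}|z-\theta_0|^{1/10}|e^{\pm i\phi}|\qquad\text{for }|z-\theta_0|\le h/2 .
\]
On this disc let $M^0=P(\zeta)(I+\chi_0j_\pm e_\pm)$, extended by $\star$, and let $\chi_1=\chi(2|z-\theta_0|/h)$. Put $E=M+\chi_1M((M^0)^{-1}-I)$, with the symmetric modification near $\theta_0+i\pi$. Since $E-M$ has compact support, we may replace $M$ by $E$ in the last two integrals of \eqref{CP}. Now
\[
\db E=(1-\chi_1)\db M+\chi_1\,\db\bigl[\chi_0(\br_\pm D_\pm^2e^{\pm i\phi}-j_\pm)\bigr]Me_\pm(M^0)^{-1}+M\bigl((M^0)^{-1}-I\bigr)\db\chi_1 .
\]
As in (ii), the first two terms have $L^1(\omega\,d\theta\,d\eta)$ norm $O(\eps t^{-11/20+}+t^{0+}\cE)$. By \eqref{CP} and (ii), $M-I$ has $L^1$ norm $O(t^{-1/2+}+t^{0+}\cE)$ on the disc. So within the same error the third term equals $-\zeta^{-1}(\mathsf be_++\iota\bar{\mathsf b}e_-)\db\chi_1$. Adding the contributions of the two discs,
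\[
\sinh\frac{cu}2=-\rho^{-\frac12}(\mathsf b+\iota\bar{\mathsf b}),\qquad\frac{icp}2=\rho^{-\frac12}e^{\theta_0}(\mathsf b-\iota\bar{\mathsf b})
\]
up to that error. Since $\bar c=\iota c$, this is (iii).
\end{proof}

\subsection{Asymptotics at the origin}
We have no regularity of $r_\pm$ at $\pm\theta_*$ yet. Near $x=0$ none is needed, because the waves emitted by the localized terms are outgoing. Let $I_*=[\theta_*-\frac14,\theta_*+\frac14]$, $A_0=A(T_*,0)$ and $\nu_0=\nu(T_*,0)$. Then $|A_0|\lesssim\eps$. Let $D$ be the function $D_+$ for $(t,x)=(T_*,0)$. On $I_*$ it is unimodular and has bounded derivative.

\begin{proposition}\label{origin}
For $1\le t\le T_*$, $|x|\le t^\delta$ and intervals $J\subset I_*$,
\[
u=2t^{-\frac12}\Re(A_0e^{it}t^{i\nu_0})+O(\eps t^{-\frac{11}{20}+}),\qquad\|m_+-D^{\sigma_3}\|_{L^2(J)}\lesssim t^{-\frac12+}|J|^{\frac12}+t^{-\frac35+}.
\]
\end{proposition}
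\begin{proof}
Integrate \eqref{evolr} over times $s\in[0,t]$, and let $r_\pm^{\rm loc}$ be the contribution of $(\alpha u^2+\beta u^3)(s,x')$ from $|x'|\le t^\delta$. The contribution of these terms from $|x'|>t^\delta$ is $O(\eps t^{-10})$ in $C^1[-2,2]$. That of $F_5$ has increments $O(\eps^2T^{-3/4+})$ in $L^2$, as in Proposition \ref{incr}. Lemma \ref{crude} and the interpolation principle therefore give $\|r_\pm-r_\pm^{\rm loc}\|_{H^{3/5}[-2,2]}\lesssim\eps$.

By \eqref{evolr}, $r_\pm^{\rm loc}$ is holomorphic for $0<\eta<\pi$, and $r^{\rm loc}_\pm e^{\pm i\phi}$ involves only the phases $(t-s)\omega+(x-x')\xi$. Hence
\[
|r_\pm^{\rm loc}(z)e^{\pm i\phi}|\lesssim\eps^2t^{0+}\int_0^t\jap s^{-1}e^{-c_0(t-s)\eta}\,ds\qquad\text{for }\pm\theta\in I_*,\ \eta\le h .
\]
Let $\chi_2(\theta)=\chi(2d(\theta)/h)$. Take for $\br_\pm$ the sum of $\chi_2(\theta)r_\pm^{\rm loc}(z)$ and the standard extension of $r_\pm-\chi_2r_\pm^{\rm loc}$. Then
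\[
\|\cW(\cdot+i\eta)\|_{L^2(\frac12\le|\theta|\le2)}\lesssim\eps t^{0+}\Bigl(\eta^{-\frac25}e^{-c_0t\eta}+\int_0^t\jap s^{-1}e^{-c_0(t-s)\eta}ds\Bigr).
\]
The integral of the right side against $\log(2/\eta)\,d\eta$ is $O(\eps t^{-3/5+})$. In particular $\cE\lesssim\eps t^{-3/5+}$. Lemma \ref{SP}(iii) now gives the first claim, by \eqref{conv}, the H\"older continuity from \eqref{reg}, and $\theta_0=O(t^{\delta-1})$.

For $\theta\in I_*$ we have $m_+=MD_+^{\sigma_3}$, and $D_+=D+O(t^{-1/2+})$ by \eqref{reg}. In the first formula of \eqref{CP}, the region $|z'-\theta|\ge\frac14$ contributes $O(t^{-1/2+})$ by Lemma \ref{SP}(ii). The rest is $O(t^{-3/5+})$ in $L^2_\theta$ by Young's inequality and the last display.
\end{proof}

\subsection{The resonant frequencies}
Let $g_0=-\frac c4\sqrt{2\pi}\,\widehat\alpha(\sqrt3)A_0^2D(\theta_*)^{-2}$. For $\theta\in I_*$ let $Y(t,\theta)$ solve
\[
\partial_tY=Y\cB_0,\quad Y(1)=I,\qquad\cB_0=\gamma_0e_++\iota\bar\gamma_0e_-,\quad\gamma_0=g_0t^{2i\nu_0-1}e^{i(2-\omega)t}.
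\]
The propagator between times $s\le t$ and its inverse have norm at most $(t/s)^{|g_0|}$, and $|g_0|+|\nu_0|\lesssim\eps^2$. At $\theta_*$ the solution is
\[
Y_0(t)=t^{\mathcal K}t^{-i\nu_0\sigma_3},\qquad\mathcal K=\begin{pmatrix}i\nu_0&g_0\\ \iota\bar g_0&-i\nu_0\end{pmatrix}.
\]
Since $\iota|g_0|^2=\frac94|A_0|^4\beta_0\beta_*$, we have $\mathcal K^2=\kappa^2I$ and $|(Y_0)_{11}(t)|^2=\cA(\log t)$. As $\cA\gtrsim1$, it follows that
\begin{equation}\label{Y0}
|Y_0|\sim|(Y_0)_{11}|,\qquad|\partial_\ell\log\cA|\lesssim\eps^2 .
\end{equation}

\begin{proposition}\label{fact}
Let $\tau=\min\{t,1/d(\theta)\}$. For $1\le t\le T_*$ and $\theta\in\R$,
\begin{equation}\label{aA}
|a(t,\theta)|^2=(1+O(\eps))\,\cA(\log\tau).
\end{equation}
For $\eta\le\frac18$ the standard extensions satisfy $|\omega^5\br_\pm|\lesssim\min\{1,\eps\log2t\}$ and
\begin{equation}\label{grad}
|\nabla\br_\pm|\lesssim\frac{\eps^2\,\mathbf 1_{d\le1/8}}{d+\eta+1/t}+\mathsf k,\qquad\|\omega^5\mathsf k(\cdot+i\eta)\|_{L^2}\lesssim\eps\eta^{-\frac7{15}} .
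\end{equation}
\end{proposition}
\begin{proof}
By \eqref{reg} and reflection, which preserves $|A_0|$, it suffices to work on $I_*$.

\step{Factorization}
Let $\tilde S=SY^{-1}$. We claim that $\|\Delta\tilde S\|_{L^2(I_*)}\lesssim\eps^2T^{-13/24+}$. Let $J=I_*\cap\{d\le T^{-1/12}\}$. Off $J$ the claim follows from Proposition \ref{incr}, because one integration by parts gives $|\Delta Y|\lesssim\eps^2T^{-1+}/d$. On $J$ we use
\[
\partial_t\tilde S=S(\cB-\cB_0)Y^{-1},\qquad\cB=-\frac c4\int F\,\Psi_+^{-1}\sigma_1\Psi_+\,dx .
\]
Replace $F$ by $\alpha u^2\mathbf 1_{|x|\le t^\delta}$, which changes it by $O(\eps^2t^{-3/2+})$ in $L^1_x$, and replace $m_+$ by $D^{\sigma_3}$. By Proposition \ref{origin} the total cost in $L^2(J)$ is $\eps^2(T^{-1/2+}|J|^{1/2}+T^{-3/5+})$. Next replace $u$ by its asymptotics at the origin. Since $\partial_tS$ and $\partial_tY^{-1}$ are $O(T^{-1+})$, Lemma \ref{planch} applies on all of $[t_1,t_2]$, and the cost is $\eps^2T^{-11/20+}$. After we remove the cutoff in $x$, the matrix $\cB$ has become off-diagonal, with upper entry
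\[
-\frac c4\sqrt{2\pi}\,\widehat\alpha(\xi)D(\theta)^{-2}e^{-it\omega}\,t^{-1}\bigl(2\Re(A_0e^{it}t^{i\nu_0})\bigr)^2 .
\]
This differs from $\gamma_0$ by two non-resonant harmonics and by a resonant one with coefficient $O(\eps^2d)$. Integration by parts bounds their contributions by $\eps^2T^{-1+}$. This proves the claim. Since $\frac8{15}<\frac{13}{24}$, the interpolation principle gives
\[
\|\tilde S-I\|_{L^\infty(I_*)}\lesssim\|\tilde S-I\|_{H^{8/15}(I_*)}\lesssim\eps .
\]

\step{The model system}
We claim that
\begin{equation}\label{Y}
Y(t,\theta)=Y_0(\tau)(I+O(\eps^2)),\qquad|\partial_\theta Y|\lesssim\eps^2\tau|Y| .
\end{equation}
The coefficients of the systems for $Y$ and $Y_0$ differ by $O(\eps^2d)$. For $s\le\tau$, Duhamel's formula thus gives
\[
|Y_0(s)^{-1}Y(s)-I|\lesssim\eps^2d\int_1^s(s/s')^{2|g_0|}|Y_0(s')^{-1}Y(s')|\,ds',
\]
so the left side is $O(\eps^2)$. For $s\ge1/d$ we have $\int_s^\infty\cB_0=O(\eps^2/sd)$, and integration by parts gives $Y(\tau)^{-1}Y(t)=I+O(\eps^2)$. Duhamel's formula also gives $|\partial_\theta Y|\lesssim\eps^2t|Y|$. Finally, the scaling $(t,\omega-2)\mapsto(Lt,(\omega-2)/L)$ only conjugates the system by $L^{i\nu_0\sigma_3}$. Differentiating at $L=1$,
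\[
(\omega-2)\partial_\omega Y=tY\cB_0(t)-\cB_0(1)Y-i\nu_0[\sigma_3,Y]=O(\eps^2|Y|).
\]

\step{Conclusion}
Now \eqref{aA} and the bound on $|\br_\pm|$ follow from \eqref{Y0} and \eqref{Y}. The functions $r_\pm$ are ratios of entries of $\tilde SY$, with denominator comparable to $|Y|$. Hence
\[
|r_\pm(\theta_1)-r_\pm(\theta_2)|\lesssim|\tilde S(\theta_1)-\tilde S(\theta_2)|+\eps^2\min\Bigl\{1+\Bigl|\log\frac{\tau(\theta_1)}{\tau(\theta_2)}\Bigr|,\ \Bigl|\int_{\theta_1}^{\theta_2}\tau\,d\theta\Bigr|\Bigr\}.
\]
Inserting this in \eqref{ext} gives \eqref{grad}.
\end{proof}

From now on $\br_\pm$ are the standard extensions. If $d(\theta_0)\geq t^{-\delta}$, then \eqref{grad} gives $\cE\lesssim\eps t^{-8/15+}$. We use Lemma \ref{SP}(i),(ii) for $\omega_0\ge t^{C_1\delta}$, with $C_1$ a large absolute constant, and Lemma \ref{SP}(iii) otherwise. This yields
\begin{equation}\label{out}
u=2\rho^{-\frac12}\Re\bigl(A(t,\theta_0)e^{i\rho}\rho^{i\nu(t,\theta_0)}\bigr)+O(\eps t^{-\frac12-\delta}),\qquad\sqrt t\,(|u|+|p|)\lesssim\omega_0^{\frac32}|\nu(t,\theta_0)|^{\frac12}+\eps ,
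\end{equation}
where the first term on each right side is omitted for $|x|\ge t$.

If $d(\theta_0)\le t^{-\delta}$, we repeat the proof of Lemma \ref{SP}(ii) with the bounds of Proposition \ref{fact}. By H\"older's inequality in $\theta$ with exponents $\frac32$ and $3$, the first term in \eqref{grad} contributes at most
\[
C\eps^2\int_0^h\eta^{-\frac13}(t\eta)^{-\frac13}e^{-c_0t\eta^2}d\eta\lesssim\eps^2t^{-\frac12}.
\]
So $\iint\omega\cW\lesssim t^{-1/2}\min\{1,\eps\log2t\}$. Since $|\nu|^{1/2}\lesssim K_a|r_+|$, and reflection handles $u_t-u_x$, the two regions together give
\begin{equation}\label{lin}
B(t)\lesssim KK_a\min\{1,\eps\log2t\}.
\end{equation}

\section{The Resonant Zone}\label{s:res}

In the first two subsections $\beta_0<0$, so that $c$ is real and $\iota=1$.

\subsection{Positivity and the Jost solutions}
For $\Im\lambda>0$ the matrix
\[
\sigma_3U+U^*\sigma_3=-\tfrac12\Im\lambda\,\bigl(I+|\lambda|^{-2}e^{-cu\sigma_1}\bigr)
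\]
is negative definite. Hence $|b_\pm|<|a_\pm|$, and $|a_\pm|\ge1$ by the minimum principle. The function
\[
\Pi:=\frac{a_+a_-}a=\frac1{1-f_+f_-}
\]
has $\Re\Pi>\frac12$. By the Schwarz--Pick lemma, $|\Pi(\theta+i\eta)|\lesssim\frac{\eta'}\eta|\Pi(\theta+i\eta')|$ for $\eta\le\eta'\le1$. Combining this with \eqref{ric} and $|f_\pm|\le1$, we obtain for $\theta\ge-3$ and $0<\eta\le1$
\begin{equation}\label{Pi}
|f_\pm|\lesssim\frac B{\sqrt t\,\omega\eta},\qquad|\Pi|\lesssim1+\frac B{\sqrt t\,\omega\eta},\qquad|\mu_\pm|\lesssim K_a|\Pi| .
\end{equation}

\begin{lemma}\label{jost}
For $t\geq1$ one has $K\lesssim t^{\delta/8}K_a^2(1+B)$.
\end{lemma}
\begin{proof}
By reflection it suffices to consider a point $\theta_1\geq0$. Suppose that $\theta_1\ge\theta_0$; in the other case exchange the signs $\pm$. Consider the disc of radius $h_1=(t\cosh\theta_1)^{-1/2}$ about $\theta_1$. On its upper half $|e^{i\phi}|\lesssim1$. There let $\tilde M=(\mu_+,\ \mu_-/a+\br_+e^{i\phi}\mu_+)$. This equals $m_+$ for $\eta=0$, so $\star$ extends it continuously to the disc. By \eqref{Pi},
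\[
|\tilde M|\lesssim K_a(1+B)h_1/|\eta|,\qquad|\db\tilde M|\lesssim|\nabla\br_+|\,|\tilde M| ,
\]
where $|\nabla\br_+|$ is extended evenly in $\eta$. Choose a complex cutoff $\tilde\chi$, supported in the disc, with $\tilde\chi(\theta_1)=1$ and $|\db\tilde\chi|\lesssim|\eta|/h_1^2$. The Cauchy--Pompeiu formula gives
\[
|\tilde\chi\tilde M|(z)\lesssim K_a(1+B)+\iint\frac{|\nabla\br_+|\,|\tilde\chi\tilde M|}{|z-z'|}.
\]
Let $\varrho=\min\{1,|z-\theta_*|\}+1/t$ and $\mathcal S=\sup\varrho^{\delta/8}|\tilde\chi\tilde M|$. The first term in \eqref{grad} contributes $O(\eps^2\mathcal S\varrho(z)^{-\delta/8})$ to the integral. By Cauchy--Schwarz in $\theta'$, the second contributes $O(\eps\mathcal St^{\delta/8}h_1^{1/30})$. Both can be absorbed, so $\mathcal S\lesssim K_a(1+B)$. This bounds $m_+(\theta_1)$, and $|m_-|\lesssim K_a|m_+|$.
\end{proof}

\subsection{A weighted sum rule}
For real $\lambda$, \eqref{jump} and $|a_\pm|^2=1+|b_\pm|^2$ give
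\begin{equation}\label{id}
\Pi-1=|b_\pm|^2-r_\pm e^{\pm i\phi}a_\pm b_\pm,\qquad2\Re\Pi-1=\frac{1+|b_+|^2+|b_-|^2}{|a|^2}.
\end{equation}
We have $\Pi-1=O(\lambda^{-2})$ at infinity, and $\Pi(-\lambda)=\overline{\Pi(\lambda)}$ on $\R$. Therefore
\begin{equation}\label{sum}
\int(\Re\Pi-1)e^\theta\,d\theta=0,\qquad\Pi(z)-1=\frac1{\pi i}\int\frac{\Re\Pi(\theta')-1}{\sinh(\theta'-z)}\,d\theta'.
\end{equation}
Let $\Pi_1=a_+b_-/a$ and $\Pi_2=a_-b_+/a$, so that $|\Pi_j|\le|\Pi|$. The function equal to $\Pi_1(\lambda)$ above the real axis and to $\overline{\Pi_2(\bar\lambda)}$ below it has, by \eqref{jump}, the jump
\begin{equation}\label{J}
\cJ:=\Pi_1-\overline{\Pi_2}=\overline{r_+e^{i\phi}b_+^2}-r_+e^{i\phi}a_+^2=\overline{r_-e^{-i\phi}a_-^2}-r_-e^{-i\phi}b_-^2 .
\end{equation}
Cauchy's formula at $\lambda=0$ and $\lambda=\infty$, with \eqref{ends} and $\cJ(-\lambda)=\overline{\cJ(\lambda)}$, gives
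\begin{equation}\label{trace}
\sinh cu=\frac2\pi\Im\int\cJ\,d\theta,\qquad cp=\frac2\pi\Re\int\cJ e^\theta\,d\theta .
\end{equation}

Now let $d(\theta_0)\le t^{-\delta}$. Put $d_1=d(\theta_0)+t^{-1/2}$ and $\Lambda^\circ=\frac2\pi\log\cA(\log\frac1{d_1})$. By \eqref{Y0}, $0\le\Lambda^\circ\lesssim\eps^2\log t$. For a parameter $\Lambda$ we rescale by
\[
z=\theta_0+R(s+iy),\qquad R=\sqrt{\Lambda/\rho}.
\]
Let $s_*$ be the coordinate of the nearer of the points $\pm\theta_*$. Call $\gamma\in(0,\frac1{100}]$ \emph{admissible} if $\bigl||s_*|-1+\gamma\bigr|>\gamma/4$. At least one of $\gamma$ and $\gamma/2$ is admissible. We take an admissible $\gamma$ and assume
\begin{equation}\label{Lam}
\Lambda^\circ+\Lambda_0(\gamma)\le\Lambda\le\delta\log t,
\end{equation}
with $\Lambda_0(\gamma)$ sufficiently large. Dependence of constants on $\gamma$ will be indicated.

The function $\psi^\circ(s)=\int_s^\infty(1-(s'-\gamma)^2)_+^{1/2}ds'$ satisfies
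\[
s+|\partial_s|\psi^\circ=\gamma+\operatorname{sign}(s-\gamma)\bigl((s-\gamma)^2-1\bigr)_+^{1/2},
\]
by the formula for the Hilbert transform of the semicircle. Let $\psi$ be its convolution with an even mollifier supported in $[-\gamma^3,\gamma^3]$. Then $\psi=\frac\pi2$ for $s\le s_1:=-1+\gamma-\gamma^3$, $\psi=0$ for $s\ge1+2\gamma$, and $0<\psi<\frac\pi2$ on $[-1+\gamma,1+\gamma]$. Moreover,
\begin{equation}\label{ell}
s+|\partial_s|\psi\ge c_\gamma\jap s\quad\text{for }s\ge s_1 .
\end{equation}
Define
\[
w_\pm=\frac{e^{-\Lambda\psi(\pm s)}-e^{-\pi\Lambda/2}}{1-e^{-\pi\Lambda/2}},\qquad w_0=1-w_+-w_-,\qquad G=w_0\Re\Pi+\sum_\pm w_\pm|b_\pm|^2,\qquad\cG=\int Ge^\theta d\theta .
\]
For large $\Lambda$ all three weights are nonnegative, and $w_0$ is supported in $|s|\le2$. By \eqref{ends}, $\cG<\infty$.

\begin{lemma}\label{key}
Let $\varphi(s)$ be smooth with compactly supported derivative. Let $H$ be holomorphic for $0<y<\frac12$ and continuous up to $y=0$, with $|H|\le\omega|a_\pm|^2$. Then
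\[
\Bigl|\int\varphi\,w_\pm r_\pm e^{\pm i\phi}H\,d\theta\Bigr|\le C_{\gamma,\varphi}\Lambda^{-\frac12}(R+\cG)+C\eps^2|\varphi(s_*)|\int_{|s-s_*|\le1}G\,d\theta ,
\]
where $C$ is independent of $\gamma$ and $\varphi$.
\end{lemma}
\begin{proof}
We treat the sign $+$; the other follows by exchanging $s$ and $-s$ in the argument.

\step{A pointwise bound}
By \eqref{id} and $\Psi_+=\Psi_-S$, on the real axis
\[
|a_+|^2\le4|a|^2\min\{|a_+|^2,|a_-|^2,\Re\Pi\}\le4|a|^2(1+G).
\]
Also $w_+|a_+|^2\le1+G$. We have $e^{-\Lambda\psi}\le w_++e^{-\pi\Lambda/2}$ everywhere, and $e^{-\Lambda\psi}\le2w_+$ for $s\ge-1+\gamma$. Hence
\[
e^{-\Lambda\psi}|a_+|^2\le2(1+G)\,\Omega,\qquad\Omega:=\begin{cases}1,&s\ge-1+\gamma,\\ \max\{1,4|a|^2e^{-\pi\Lambda/2}\},&s<-1+\gamma.\end{cases}
\]
The function $\cA\geq1$ is bounded or increasing. So \eqref{Y0} and \eqref{aA} give $|a|^2\lesssim e^{\pi\Lambda^\circ/2}(1+d_1/d)$, and \eqref{Lam} gives $\Omega\le\max\{1,\gamma d_1/(100d)\}$. Thus $\log\Omega$ is supported in $d\le\gamma d_1/100$ and has integral $O(\gamma d_1)$. We have $d_1\le R(1+|s_*|)$, and admissibility gives $|s_*+1-\gamma|\geq\gamma(1+|s_*|)/12$. The support of $\log\Omega$ therefore lies at distance $\gtrsim\gamma d_1$ from $\{s\ge s_1\}$. It follows that $\cP[\log\Omega]\lesssim1$ there, uniformly in $\gamma$. Jensen's inequality now gives
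\[
|a_+(z)|^2\lesssim e^{\Lambda\cP\psi}\bigl(1+\cP[\sqrt G]^2\bigr)\quad\text{for }s\geq s_1 .
\]
Next, $\cP\psi=\psi-y|\partial_s|\psi+O_\gamma(y^2)+O(Ry)$ and $\Im\phi=\rho\sinh(Rs)\sin(Ry)$. By \eqref{ell} there is $y_0=y_0(\gamma)<\frac12$ such that, for $s\ge s_1$, $y\le y_0$ and $|\theta|\le3$,
\begin{equation}\label{pw}
e^{-\Lambda\psi(s)}|a_+|^2|e^{i\phi}|\le Ce^{-c_\gamma\Lambda y\jap s}\bigl(1+\cP[\sqrt G]^2\bigr).
\end{equation}

\step{Stokes' theorem}
Extend $w_+$ to $\mathbf w$ by replacing $\psi(s)$ with $\psi(s)+iy\psi'(s)$. Then $\mathbf w=0$ for $s\le s_1$, $|\mathbf w|\lesssim e^{-\Lambda\psi}$, and $|\db\mathbf w|\lesssim_\gamma R^{-1}\Lambda ye^{-\Lambda\psi}\mathbf 1_{|s|\le2}$. The integral in the lemma is bounded by
\[
2\iint\bigl|\db\bigl(\varphi\,\mathbf w\,\chi(y/y_0)\,\br_+\bigr)\bigr|\,|e^{i\phi}H|\,d\theta\,d\eta .
\]
Consider first the term $\mathsf k$ in \eqref{grad}, the farther resonant point, and the region $|\theta|\ge3$. There we use $|a_+|\lesssim t^\delta$, \eqref{expo} for $s\ge0$, and $|e^{i\phi}|\lesssim t^\delta$ for $s_1\le s\le0$. These parts are bounded by
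\[
C_{\gamma,\varphi}\Bigl(t^{-1+}+t^{0+}\int_0^R\eta^{-\frac7{15}}\bigl(R^{\frac12}+(t\eta)^{-\frac12}\bigr)d\eta\Bigr)\lesssim_{\gamma,\varphi}t^{-\frac12}\le\Lambda^{-\frac12}R .
\]

In the remaining parts we use \eqref{pw}. Each is then of the form $\int(1+\cP[\sqrt G]^2)\,d\mu$, which by Carleson's theorem is at most the mass of $\mu$ plus $C\|\mu\|_C\,\cG$. If $\db$ does not fall on $\br_+$, then $\mu$ has density $O_{\gamma,\varphi}\bigl(R^{-1}(1+\Lambda y)e^{-c_\gamma\Lambda y\jap s}\bigr)$, and on its support either $s$ is bounded or $y\ge y_0/2$. Its mass is $O_{\gamma,\varphi}(R/\Lambda)$ and its Carleson norm is $O_{\gamma,\varphi}(1/\Lambda)$.

The singular term in \eqref{grad} gives the density
\[
\frac{C\eps^2|\varphi(s)|\,e^{-c_\gamma\Lambda y\jap s}}{R\,(|s-s_*|+y)} .
\]
By H\"older's inequality, as before \eqref{lin}, its mass is $O_{\gamma,\varphi}(R\Lambda^{-2/3})$. The part $|s-s_*|\ge\frac12$ has Carleson norm $O_{\gamma,\varphi}(1/\Lambda)$. So has the error made by replacing $\varphi(s)$ with $\varphi(s_*)$ in the other part. What is left has Carleson norm at most $C\eps^2|\varphi(s_*)|$, and we apply this bound to $\sqrt G\,\mathbf 1_{|s-s_*|\le1}$. For the rest of $\sqrt G$ we use the mass bound, because $\cP[\sqrt G\,\mathbf 1_{|s-s_*|>1}]^2\lesssim\cG/R$ on $|s-s_*|\le\frac12$.
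\end{proof}

\begin{proposition}\label{zone}
Under \eqref{Lam} one has $\cG\lesssim R$ and $|u|+|p|\lesssim R$, uniformly in $\gamma$.
\end{proposition}
\begin{proof}
By \eqref{id},
\begin{equation}\label{split}
\Re\Pi-1=G-w_0-\sum_\pm w_\pm\Re\bigl(r_\pm e^{\pm i\phi}a_\pm b_\pm\bigr).
\end{equation}
Insert this in the first identity of \eqref{sum}, and apply Lemma \ref{key} with $\varphi=1$. We get
\[
\cG\le CR+(C_\gamma\Lambda^{-1/2}+C\eps^2)(R+\cG),
\]
and so $\cG\lesssim R$.

Next insert \eqref{split} in the second identity of \eqref{sum} at $z_1=\theta_0+iR$. Lemma \ref{key} applies to constant multiples of $Ra_\pm b_\pm/\sinh(z-z_1)$ and $Ra_\pm b_\pm/\sinh(z-\bar z_1)$. It gives $|\Pi(z_1)|\lesssim1$. By the Schwarz--Pick lemma, $|\Pi_j|\le|\Pi|\lesssim1/y$ for $|s|\le4$ and $y\le1$.

Split the integrals in \eqref{trace} with $\chi(s/4)$. The outer parts are $O(R)$ by \eqref{J} and Lemma \ref{key}. For the inner parts, extend $\chi(s/4)$ to $0\le y\le1$ with $\db$-derivative $O(y/R)$, and apply Stokes' theorem to $\Pi_1$ and $\Pi_2$ separately. They are $O(R)$ as well.
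\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{ss:T1}
Let first $t\le\eps^{-1/2}$. Energy conservation gives $\|\cN\|_{H^1}\lesssim\eps^2$, so $(u,u_t)$ differs from the free solution by $O(\eps^2t)$ in $H^2\times H^1$. Hence $B\lesssim\eps$. The first bound of Lemma \ref{energy} gives $\|Q\|_{L^1}\lesssim\eps\jap t^{1/2}\ll1$ for $|\lambda|\geq1$. So \eqref{boot} holds for these times with $C_0/2$ in place of $C_0$.

Now assume \eqref{boot} on $[0,T_*]$, and let $\eps^{-1/2}\le t\le T_*$.

\step{The case $\beta_0>0$}
The matrices $m_\pm$ are unitary, and $K_a\lesssim1$ by \eqref{aA}. Thus \eqref{lin} gives $B\lesssim\min\{1,\eps\log t\}$.

\step{The case $\beta_0<0$}
By \eqref{Y0} and \eqref{aA}, $K_a\lesssim t^{C\eps^2}$. In the resonant zone apply Proposition \ref{zone} with $\gamma\in\{\frac1{100},\frac1{200}\}$ and $\Lambda=\Lambda^\circ+\Lambda_0(\gamma)$. Outside it apply \eqref{out}. Together with reflection this gives $B^2\lesssim1+\log\cA(\log t)\lesssim\log t$. Lemma \ref{jost} then yields $K\lesssim t^{\delta/4}$, and \eqref{lin} yields $B\lesssim\eps t^{\delta/2}$.

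\smallskip
In both cases the left side of \eqref{boot} is $O(t^{\delta/2})$. For small $\eps$ this improves \eqref{boot}, which therefore holds for all times by continuity. By \eqref{conv}, $A(t,\cdot)$ converges locally uniformly on $\R\setminus\{\pm\theta_*\}$ to a continuous function $A$, and by \eqref{reg}, $\nu(t,\cdot)$ converges in $L^1$. So all preceding arguments apply with $T_*=\infty$, and they give \eqref{dec}.

The asymptotics \eqref{asy} follow from \eqref{out} and \eqref{conv}. The decay of $A$ follows from \eqref{reg}, and \eqref{prof} is the limit of \eqref{aA}. At $\theta=0$, Proposition \ref{incr} and the Born approximation at $t=0$ give
\[
r_+(\infty,0)=-\frac c4\int(u_1+iu_0)\,dx+O(\eps^2).
\]
Inserting this in \eqref{defAt} gives the formula for $A_0$. \qed

\subsection{Proof of Theorem \ref{T2}}
To prove \eqref{amp} it suffices to show that every sequence of points in the resonant zone with $t\to\infty$ has a subsequence along which it holds. By \eqref{defA}, $\Lambda^\circ\gtrsim\log\cA(\log t)\to\infty$. Take $\Lambda=\Lambda^\circ+\sqrt{\Lambda^\circ}$, and pass to a subsequence with $s_*\to s_\infty\in[-\infty,\infty]$. There are arbitrarily small $\gamma$ that are eventually admissible and satisfy \eqref{Lam}.

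By \eqref{dec}, $B\lesssim\sqrt\Lambda$. So \eqref{Pi} gives $|\Pi|\lesssim1+1/y$, $|\Pi-1|\lesssim y^{-2}$ and $|\Pi_j|\lesssim1/y$. Along a further subsequence, $2\Pi-1$, $\Pi_1$ and $\Pi_2$ converge locally uniformly, as functions of $\mathsf s=s+iy$ with $y>0$. Call the limits $\mathsf h$, $q_1$ and $q_2$. By the same bounds the boundary values converge as distributions.

\step{Boundary values}
Apply Lemma \ref{key} to test functions supported in $\{|s|>1\}\setminus\{s_\infty\}$, with $\gamma$ small. By \eqref{id} and \eqref{J}, we obtain $\Im\mathsf h=0$ and $q_1=\bar q_2$ on this set.

On $|s|\le1-\gamma$ we have $w_\pm\gtrsim e^{-\Lambda(\pi/2-c_\gamma)}$. There, \eqref{Y0} and \eqref{aA} give $|a|^2\gtrsim\Lambda^{-1/2}e^{\pi\Lambda^\circ/2}$. Hence \eqref{id} shows that
\[
0\le2\Re\Pi-1\lesssim_\gamma e^{-c_\gamma\Lambda/2}(1+G).
\]
Since $\cG\lesssim R$, we conclude that $\Re\mathsf h=0$ on $(-1,1)$.

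\step{Identification of the limit}
By Schwarz reflection, $\mathsf h$ extends to the complement of $[-1,1]\cup\{s_\infty\}$, with $\Re\mathsf h\ge0$. Isolated singularities of such a function are removable. So $\mathsf h$ is holomorphic off $[-1,1]$, including at infinity, where $\mathsf h=1+O(\mathsf s^{-2})$.

The square $\mathsf h^2$ also extends across $(-1,1)$, where it is nonpositive. The bound $|\mathsf h|\lesssim1+1/|y|$ allows at most double poles of $\mathsf h^2$ at $\pm1$. They are at most simple, because $\mathsf h^2$ changes sign there. Thus $\mathsf h^2=1+k/(\mathsf s^2-1)$ with $k\ge1$. If $k>1$, then $\mathsf h^2$ would have a simple zero in the upper half-plane, which is impossible. Therefore
\[
\mathsf h=\frac{\mathsf s}{\sqrt{\mathsf s^2-1}},\qquad q_1q_2=\frac{\mathsf h^2-1}4=\frac1{4(\mathsf s^2-1)},
\]
where we used $\Pi_1\Pi_2=\Pi(\Pi-1)$. Since $|q_j|\le1+|\mathsf h|$, the function $q_1$ extends holomorphically off $[-1,1]$ by $\overline{q_2(\bar{\mathsf s})}$. At infinity $q_1=q/\mathsf s+O(\mathsf s^{-2})$, and the last display gives $|q|=\frac12$. Consequently, for every $L\ge4$,
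\[
R^{-1}\int\chi(s/L)\,\cJ\,d\theta\to-2\pi iq .
\]

\step{The tails}
Let $\varphi=1-\chi(s/L)$. If $s_\infty$ is finite, then eventually $\varphi(s_*)=0$ for large $L$. By Lemma \ref{key}, the parts of \eqref{trace} containing $\varphi$ are then $o(R)$.

If $s_\infty$ is infinite, let $\cG_L=\int\varphi Ge^\theta d\theta$. By \eqref{sum}, \eqref{split} and Lemma \ref{key},
\[
\cG_L\le\Bigl|\int\chi(s/L)(\Re\Pi-1)e^\theta d\theta\Bigr|+o(R)+C\eps^2\cG_L .
\]
Since $\int\chi(s/L)(\Re\mathsf h-1)\,ds=O(1/L)$, we get $\cG_L\lesssim R/L+o(R)$. By Lemma \ref{key}, the same bound holds for the parts of \eqref{trace} containing $\varphi$.

Letting $L\to\infty$, we find in both cases $c(e^{-\theta_0}p+iu)=-4iqR+o(R)$. Since $c^2=6|\beta_0|$ and $R^2=(2+o(1))\Lambda^\circ/t$, this proves \eqref{amp}.

\step{The supremum}
By \eqref{amp} in the resonant zone, and by \eqref{asy} and \eqref{prof} outside it,
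\begin{equation}\label{sup}
\|u(t)\|_{L^\infty}^2\le\frac{8+o(1)}{3\pi|\beta_0|t}\log\cA(\tfrac12\log t).
\end{equation}
For the converse, write $p=x^{-1}Zu+(1-t/x)u_x$. By Proposition \ref{local} and an integration by parts, the mean of $p$ over $|x-\frac{\sqrt3}2t|\le t^{1/2}$ is $O(t^{-3/4+})$. So $p=O(t^{-3/4+})$ at some point of this interval. At that point $d_1\sim t^{-1/2}$, and \eqref{amp} shows that equality holds in \eqref{sup}. Finally, $\log\cA(\frac12\log t)$ is asymptotic to $\kappa\log t$ if $\beta_*<\beta_0<0$, with $\kappa>0$, and to $2\log\log t$ if $\beta_0=\beta_*$. This gives \eqref{slow}. \qed

\end{document}
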